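\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\e{\epsilon}

\begin{document}

\title{{\bf Universality of the left Tracy-Widom tail for Wigner matrices}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The logarithms of the GOE and GUE Tracy-Widom distribution functions at $-s$ are asymptotic to $-\beta s^3/24$. We prove that the rescaled largest eigenvalue of an $N\times N$ Wigner matrix with bounded, symmetrically distributed entries obeys the same law, with the same constant, whenever $1\ll s\ll N^{2/3}$. This is the whole range in which the law can hold, and random $\pm1$ matrices are included. The proof uses no formula for the eigenvalue density. We tilt the law of the matrix by a soft wall and show that a single row of the tilted matrix is a high temperature spin system.
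\end{abstract}

\section{Introduction}

Write $F_1$ and $F_2$ for the Tracy-Widom distribution functions \cite{TW1,TW2} of the Gaussian orthogonal and unitary ensembles. As $s\to\infty$,
\begin{equation}\label{TWtail}
F_1(-s)\sim\frac{\tau_1}{s^{1/16}}\,e^{-\frac1{24}s^3-\frac1{3\sqrt2}s^{3/2}},
\qquad
F_2(-s)\sim\frac{\tau_2}{s^{1/8}}\,e^{-\frac1{12}s^3}.
\end{equation}
The constant $\tau_2$ was evaluated by Deift, Its, and Krasovsky \cite{DIK}, and both constants by Baik, Buckingham, and DiFranco \cite{BBD}. These formulas describe the limit laws. We ask how far they describe a finite random matrix that has no integrable structure.

Let $\nu$ be a symmetric probability measure of variance one on an interval $[-K,K]$. Let $H=N^{-1/2}(X_{ij})$ be an $N\times N$ Hermitian matrix whose entries $X_{ij}$, $i\le j$, are independent. For $i<j$, in the case $\beta=1$ the entry $X_{ij}$ has law $\nu$. In the case $\beta=2$ the real and imaginary parts of $\sqrt2X_{ij}$ are independent with law $\nu$. The diagonal entries have a common symmetric law on $[-K,K]$. Denote the eigenvalues by $\lambda_1\ge\dots\ge\lambda_N$. Soshnikov \cite{So} proved that for fixed $s$,
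\begin{equation}\label{Sosh}
\lim_{N\to\infty}\PP\big(\lambda_1\le 2-sN^{-2/3}\big)=F_\beta(-s).
\end{equation}
Our main result allows $s$ to grow with $N$.

\begin{thm}\label{main}
Let $s=s_N$ satisfy $s\to\infty$ and $s=o(N^{2/3})$. Then
\begin{equation}\label{maineq}
\PP\big(\lambda_1\le 2-sN^{-2/3}\big)=\exp\Big(-\frac{\beta}{24}s^3\,(1+o(1))\Big).
\end{equation}
The same is true with $\lambda_k$ in place of $\lambda_1$ if $1\le k=o(s^{3/2})$.
\end{thm}

\begin{remark}
The range of $s$ is optimal. For bounded $s$ one has \eqref{Sosh}, and for $s$ of order $N^{2/3}$ the cubic law fails already in the Gaussian ensembles \cite{DM}. The theorem concerns the leading term in \eqref{TWtail}; we make no claim about the lower order terms. Boundedness and symmetry of $\nu$ are both used in Lemma~\ref{quad}, and we have not removed either assumption.
\end{remark}

\subsection{Small deviation bounds}

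The theorem gives estimates that are uniform in $N$.

\begin{cor}
For every $\gamma>0$ there are $s_0,c_0>0$ such that
\begin{equation}\label{unif}
F_\beta(-s)^{1+\gamma}\le\PP\big(\lambda_1\le2-sN^{-2/3}\big)\le F_\beta(-s)^{1-\gamma},
\qquad s_0\le s\le c_0N^{2/3}.
\end{equation}
There are also $c,C>0$ such that for all $N$ and all $s\ge0$,
\begin{equation}\label{LRbound}
\PP\big(\lambda_1\le2-sN^{-2/3}\big)\le Ce^{-cs^3}.
\end{equation}
\end{cor}

Indeed, a failure of \eqref{unif} would produce a sequence contradicting \eqref{TWtail} and \eqref{maineq}. Since $\lambda_1\ge H_{11}\ge-K$, the probability in \eqref{LRbound} vanishes for $s>(2+K)N^{2/3}$. For the remaining $s$ one applies \eqref{unif} at a small fixed multiple of $s$.

\subsection{Earlier work on the left tail}

Much is known when the eigenvalues form a log-gas. For the limit law with general $\beta$, the leading term was found by Ram\'irez, Rider, and Vir\'ag \cite{RRV}. The full expansion was predicted in \cite{BEMN}, and a proof appears in the recent preprint \cite{Du}. For finite Gaussian $\beta$-ensembles, Ledoux and Rider \cite{LR} proved \eqref{LRbound}, and sharp exponents were studied in \cite{BBBK}. All of these works rest on the joint density or on the tridiagonal model.

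The corresponding problem for Wigner matrices is discussed in \cite{Le}. The right tail can be reached by the moment method \cite{FS} and, on the macroscopic scale, by spherical integrals \cite{GH}. The left tail is different, because about $s^{3/2}$ eigenvalues have to move together. The closest earlier result that we know is due to Erd\H os and Xu \cite{EX}. They obtain left tail estimates by Green function comparison, under weaker assumptions on the entries than ours, for $s$ up to order $(\log N)^{1/3}$. At the other end, concentration of measure gives the bound $e^{-cN^2}$ for $s$ of order $N^{2/3}$ \cite{GZ}. Between these ranges, eigenvalue rigidity \cite{EYY} shows that the probability is small. To our knowledge neither an upper nor a lower bound with the exponent $s^3$ was available there. The obstacle is that the event of interest lies inside the exceptional set of the local semicircle law.

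\subsection{Outline of the proof}

Throughout the paper,
\begin{equation}
\delta=sN^{-2/3}\to0,\qquad \Omega=N\delta^{3/2}=s^{3/2}\to\infty .
\end{equation}
We replace the constraint $\lambda_1\le E$, where $E=2-t\delta$, by a weight
\[
\exp\Big(-\frac\beta2\,\Omega\sum_a\Phi\Big(\frac{\lambda_a-E}\delta\Big)\Big).
\]
Here $\Phi$ is a bounded function that is almost zero on the negative axis and rises steeply after the origin. Up to a factor $-\frac\beta2\Omega^2$, the logarithmic derivative in $t$ of the partition function is the pressure that the eigenvalues exert on this wall. We show that the pressure is close to $t^2/4$. The constant in \eqref{maineq} then arises as $\frac\beta2\int_0^1\frac{t^2}4dt$. For log-gases, such computations by means of loop equations are classical \cite{Jo,BEMN}.

The first new step is to obtain a loop equation for the tilted Wigner matrix, whose entries are dependent. We take $\Phi'$ rational. Given the rest of the matrix, the weight then depends on one row through finitely many quadratic forms, and can be linearized around a self-consistent point. The row becomes a spin system whose interaction matrix has norm $O(\sqrt\delta)$. Although its law may be very far from a product measure, we can compute its covariance. For this we use the decomposition of Bauerschmidt and Bodineau \cite{BB}.

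The loop equation gives the upper bound in \eqref{maineq}. For the lower bound we must show that, with probability bounded away from zero, no eigenvalue at all has passed through the soft wall. This is invisible at the exponential scale $\Omega^2$. We detect such eigenvalues with a barrier in the spirit of \cite{BSS,SV}, and exclude them using the exchangeability of the rows.

Section~\ref{secquad} treats the spin system. The loop equation is derived in Section~\ref{secloop}, and the pressure is extracted from it in Section~\ref{secpressure}. The two bounds in Theorem~\ref{main} are proved in Sections~\ref{secupper} and~\ref{seclower}.

\section{Quadratic tilts of a random vector}\label{secquad}

We write $\|\cdot\|$ and $\|\cdot\|_2$ for the operator and Hilbert-Schmidt norms. Let $x$ be a vector of $n$ independent copies of $X_{12}$. For a Hermitian matrix $B$, real if $\beta=1$, let $Q_B$ be the law of $x$ reweighted by $\exp(-\frac\beta2x^*Bx)$. Expectation under this law is written $Q_B[\,\cdot\,]$.

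\begin{lemma}\label{quad}
There are $a_0,c,C>0$, depending only on $\nu$, such that the following holds when $\|B\|\le a_0$.

{\rm(a)} For every complex matrix $M$ we have $|Q_B[x^*Mx]-\tr M|\le C\|B\|_2\|M\|_2$, and
\begin{equation}\label{HW}
Q_B\big(|x^*Mx-Q_B[x^*Mx]|>\tau\big)\le4\exp\Big(-c\min\Big\{\frac{\tau^2}{\|M\|_2^2},\frac\tau{\|M\|}\Big\}\Big),\qquad\tau>0.
\end{equation}
In particular, the centered form has $L^p$ norm at most $C_p\|M\|_2$.

{\rm(b)} Let $b=\max_k|B_{kk}|$. Then $Q_B[xx^*]=I-B+R$, where
\begin{equation}\label{Rbound}
\|R\|\le C(\|B\|^2+b),\qquad\|R\|_2\le C(\|B\|\,\|B\|_2+b\sqrt n).
\end{equation}
\end{lemma}

\begin{proof}
By separating real and imaginary parts, we may assume that $\beta=1$ and that $M$ is real symmetric. For a function $\phi$ of $x$, let $\osc_k\phi$ be its oscillation as $x_k$ ranges over $[-K,K]$ with the other coordinates fixed. We first show that for $\|B\|\le2a_0$,
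\begin{equation}\label{Poin}
\Var_{Q_B}\phi\le C\sum_kQ_B\big[(\osc_k\phi)^2\big].
\end{equation}

Following \cite{BB}, put $\Gamma=3a_0I-B$, and write $e^{x^T\Gamma x/2}$ as the average of $e^{\langle y,x\rangle}$ over a centered Gaussian vector $y$ with covariance $\Gamma$. This exhibits $Q_B$ as a mixture over $y$ of product measures, with $k$th factor proportional to $e^{y_kx-3a_0x^2/2}\nu(dx)$. Let $e^{\psi(y_k)}$ be the total mass of the latter measure. The mixing density is proportional to
\[
\exp\Big(-\frac12y^T\Gamma^{-1}y+\sum_k\psi(y_k)\Big).
\]
We have $\psi''\le K^2$ and $\Gamma^{-1}\ge(5a_0)^{-1}I$. For small $a_0$ the Hessian of the exponent is therefore at most $-I$. By the Brascamp-Lieb inequality \cite{BL}, the variance of a function of $y$ is at most the mean square of its gradient. The derivative of $Q_B[\phi\mid y]$ in $y_k$ is the conditional covariance of $\phi$ and $x_k$, which is bounded by $K\,Q_B[\osc_k\phi\mid y]$. Also $\Var(\phi\mid y)\le\sum_kQ_B[(\osc_k\phi)^2\mid y]$ by the Efron-Stein inequality. These facts give \eqref{Poin}.

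(a) The vector $x$ is centered under $Q_B$, because $\nu$ is symmetric. Applied to linear functions, \eqref{Poin} shows that $\Sigma=Q_B[xx^T]$ satisfies $\|\Sigma\|\le C$. Since
\[
\osc_k(x^TMx)\le C\Big|\sum_{l\ne k}M_{kl}x_l\Big|+C|M_{kk}|,
\]
a second application gives $\Var_{Q_B}(x^TMx)\le C\|M\|_2^2$, uniformly over $\|B\|\le2a_0$. The derivative of $Q_{\theta B}[x^TMx]$ in $\theta$ is a covariance of two quadratic forms, and this proves the first assertion. The second derivative of $\log Q_B[e^{\theta x^TMx}]$ is a variance under $Q_{B-2\theta M}$. It is thus at most $C\|M\|_2^2$ for $|\theta|\,\|M\|\le a_0/2$, and Chernoff's bound gives \eqref{HW}.

(b) Let $B'$ be the off-diagonal part of $B$. Put $f=B'x$ and $d_k^2=\sum_{l\ne k}B_{kl}^2\le\|B\|^2$. Part (a), applied to the form $f_k^2$, shows that $f_k$ has $L^p$ norm at most $C_pd_k$.

Given the other coordinates, $x_k$ has law proportional to $e^{-f_kx-B_{kk}x^2/2}\nu(dx)$. The variance and the second moment of this law are even functions of $f_k$ with bounded derivatives, and both equal $1+O(b+f_k^2)$. Its mean is therefore $-f_k+e_k(f_k)$, where
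\[
e_k(0)=0,\qquad|e_k'(f_k)|\le C(b+f_k^2),\qquad|e_k''|\le C.
\]
Let $e$ be the vector with entries $e_k(f_k)$. Conditioning on the coordinates other than $x_k$ in each entry $\Sigma_{kl}$, we obtain
\begin{equation}\label{Sigma}
\Sigma=I-B'\Sigma+Q_B[ex^T]+R_0,
\end{equation}
where $R_0$ is diagonal with entries $O(b+d_k^2)$. Thus $R_0$ obeys \eqref{Rbound}.

We check that $Q_B[ex^T]$ does too. Since $\|\Sigma\|\le C$ and $b\le\|B\|$,
\[
\|Q_B[ex^T]\|_2^2\le C\sum_kQ_B[e_k^2]\le C\|B\|^2\|B\|_2^2,
\qquad
\|Q_B[ex^T]\|^2\le C\sup_{|v|=1}\Var_{Q_B}\langle v,e\rangle .
\]
By Taylor's formula,
\[
\osc_l\langle v,e\rangle\le C\Big|\sum_kv_ke_k'(f_k)B'_{kl}\Big|+C\sum_k|v_k|B_{kl}^2 .
\]
The matrix $(B_{kl}^2)$ has row sums, and hence norm, at most $\|B\|^2$. Moreover $Q_B[e_k'(f_k)^2]\le C\|B\|^2$. Hence \eqref{Poin} gives $\Var_{Q_B}\langle v,e\rangle\le C\|B\|^4$, as required.

Now \eqref{Sigma} implies $\|\Sigma-I\|\le C\|B\|$. Consequently each term of
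\[
R=(B-B')-B'(\Sigma-I)+Q_B[ex^T]+R_0
\]
obeys \eqref{Rbound}.
\end{proof}

\section{The loop equation}\label{secloop}

The main result of this section is Lemma~\ref{loop}. For a continuous real function $r$, put $|r|_*=\sup_v(1+v^4)|r(v)|$. Call $r$ \emph{admissible} if it is rational with simple poles and $|r|_*<\infty$. There are then finitely many $\zeta_j$ in the upper half-plane $\mathbb C_+$, and coefficients $c_j$ with $\Re\sum c_j=0$, such that
\begin{equation}\label{rPhi}
r(v)=-\Re\sum_j\frac{c_j}{\zeta_j-v},\qquad
\Phi(v):=\int_{-\infty}^vr=\Re\sum_jc_j\log(\zeta_j-v).
\end{equation}
All logarithms are principal.

Fix an admissible $r$. For $t\in[0,1]$ put $E=2-t\delta$, $v_a=(\lambda_a-E)/\delta$, and
\begin{equation}
Z_r(t)=\int\exp\Big(-\frac\beta2\Omega\sum_a\Phi(v_a)\Big)\,d\PP .
\end{equation}
Let $\mu$ be the probability measure obtained by normalizing the integrand. From now on $\EE$ denotes expectation under $\mu$. The measure $\mu$ is invariant under simultaneous permutations of rows and columns.

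Let $\rho$ be the measure that gives mass $1/\Omega$ to each $v_a$. Set $G(z)=(z-H)^{-1}$, $m(z)=N^{-1}\tr G(z)$, and
\begin{equation}\label{gdef}
g(\zeta)=\frac{m(E+\delta\zeta)-1}{\sqrt\delta}=\int\frac{\rho(dv)}{\zeta-v}-\frac1{\sqrt\delta},
\qquad
T(\zeta)=\int\frac{r(v)\rho(dv)}{\zeta-v},
\qquad Y=1+|g(i)|.
\end{equation}
These quantities are defined for minors of $H$ with the same normalizing factors $N$ and $\Omega$. A superscript $\circ$ refers to the minor $H^\circ$ in
\[
H=\begin{pmatrix}h&x^*/\sqrt N\\ x/\sqrt N&H^\circ\end{pmatrix}.
\]
With $q(z)=N^{-1}x^*G^\circ(z)x$, Schur's formula reads
\begin{equation}\label{Schur}
S(z):=z-h-q(z)=\frac1{G_{11}(z)}=\frac{\det(z-H)}{\det(z-H^\circ)},
\qquad m(z)-m^\circ(z)=\frac{S'(z)}{NS(z)} .
\end{equation}

Fix a finite set $\mathcal Z\subset\mathbb C_+$ that contains $i$ and the $\zeta_j$. In this section constants may depend on $r$, $\mathcal Z$, and the laws of the entries. All estimates are uniform in $t\in[0,1]$, and remain uniform when $r$ is replaced by $\theta r$ with $0\le\theta\le1$. An event is \emph{negligible} if its $\mu$-probability is $O(N^{-p})$ for every $p$. The quantities we integrate are bounded by powers of $N$, so negligible events can be discarded. We often use that $\delta\ge N^{-2/3}$ for large $N$.

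Since $\int(1+v^2)^{-1}\rho(dv)=|\Im g(i)|$, for $\zeta\in\mathcal Z$ and $z=E+\delta\zeta$ we have
\begin{equation}\label{basic}
1+|g(\zeta)|\asymp Y,\qquad|T(\zeta)|\le CY,\qquad\|G(z)\|\le\frac C\delta,\qquad\|G(z)\|_2^2\le\frac{CNY}{\sqrt\delta},
\end{equation}
and likewise for $H^\circ$. Interlacing of eigenvalues gives
\begin{equation}\label{interlace}
|m(z)-m^\circ(z)|\le\frac\pi{N\Im z},\qquad
\Big|\sum_a\Phi(v_a)-\sum_a\Phi(v_a^\circ)\Big|\le\int|r| .
\end{equation}
In particular $g(\zeta)-g^\circ(\zeta)=O(1/\Omega)$ and $Y^\circ\asymp Y$.

\subsection{Bound on the resolvent}

\begin{lemma}\label{weak}
Outside a negligible event, $H$ and each of its principal minors of size $N-1$ have resolvents satisfying
\begin{equation}\label{good}
\max_k|G_{kk}(E+\delta\zeta)-1|\le C\delta^{1/10},\qquad\zeta\in\mathcal Z .
\end{equation}
\end{lemma}

We call a matrix \emph{good} if it satisfies \eqref{good}. A good matrix has $Y\le C\delta^{-2/5}$.

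\begin{proof}
We give the proof for $H$. For a minor, the only change is a harmless factor $1-1/N$ in the relation between $m$ and the average of the $G_{kk}$.

By \eqref{interlace}, the conditional law under $\mu$ of any entries of one row, given all other independent entries, has density at most $e^{C\Omega}$ with respect to the product law. Let
\[
\mathcal D=\{z:|\Re z-2|\le1,\ c_1\delta\le\Im z\le1\},\qquad c_1=\min_{\zeta\in\mathcal Z}\Im\zeta .
\]
On $\mathcal D$ we have $\|G^\circ\|\le C/\delta$ and $\|G^\circ\|_2^2\le CN|m^\circ|/\delta$. By \eqref{HW} with $B=0$,
\[
\mu\big(|q-m^\circ|>\delta^{1/5}(1+|m^\circ|)\big)\le4\exp\big(CN\delta^{3/2}-cN\delta^{7/5}\big).
\]
This event is negligible, since $N\delta^{7/5}\ge N^{1/15}$. Take a union bound over the rows and over an $N^{-10}$-net of $\mathcal D$. We find that outside a negligible event, for all $z\in\mathcal D$ and all $k$,
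\begin{equation}\label{xi}
\frac1{G_{kk}}=z-m-\xi_k,\qquad|\xi_k|\le C\delta^{1/5}(1+|m|).
\end{equation}

If $|m|>10$, then \eqref{xi} gives $|G_{kk}|\le1$ for all $k$, which is absurd. So $|m|\le10$. Wherever $|z-m|\ge\delta^{1/10}$, averaging over $k$ gives $m(z-m)=1+O(\delta^{1/10})$, and hence $|z-m|\ge1/11$. The set $\mathcal D$ is connected, and $|z-m|\ge1$ when $\Im z=1$. Therefore $|z-m|\ge1/11$ throughout $\mathcal D$, and $m(z-m)=1+O(\delta^{1/5})$. For $z=2+O(\delta)$ this says that $(m-1)^2=O(\delta^{1/5})$. Now \eqref{good} follows from \eqref{xi}.
\end{proof}

\subsection{The law of one row}

Let $B_0=\sqrt\delta\,r((H^\circ-E)/\delta)$.

\begin{lemma}\label{row}
Let $H^\circ$ be good and $|h|\le K/\sqrt N$. There is a matrix $B$ with
\begin{equation}\label{Bbounds}
\begin{gathered}
\|B\|\le C\sqrt\delta,\qquad\|B\|_2^2\le CN\delta^{5/2}Y^\circ,\qquad\max_k|B_{kk}|\le C\delta^{3/2},\\
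\|B-B_0\|\le C\delta^{3/5},\qquad\|B-B_0\|_2^2\le CN\delta^{5/2+1/5}Y^\circ,
\end{gathered}
\end{equation}
such that the conditional law of $x$ under $\mu$, given $H^\circ$ and $h$, has a density $\varphi$ with respect to $Q_B$ satisfying
\begin{equation}\label{density}
\|\varphi-1\|_{L^2(Q_B)}\le C\delta^{3/5}.
\end{equation}
Under this conditional law, $1/S(E+\delta\zeta)$ has bounded moments of every order for $\zeta\in\mathcal Z$.
\end{lemma}

\begin{proof}
Put $z_j=E+\delta\zeta_j$ and $q_j=q(z_j)$. By \eqref{Schur}, the difference $\sum_a\log(\zeta_j-v_a)-\sum_a\log(\zeta_j-v_a^\circ)$ is a logarithm of $S(z_j)/\delta$. By interlacing its imaginary part lies in $(0,\pi)$, so it is the principal one. In view of \eqref{rPhi}, the conditional law of $x$ is the product law reweighted by $e^{-\Psi}$, where
\[
\Psi=\frac\beta2\,\Omega\,\Re\sum_jc_j\log(z_j-h-q_j).
\]
By \eqref{interlace}, $|\Psi|\le C\Omega$.

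Let $p=(p_j)$ lie in the polydisc $|p_j-1|\le1/4$. Expand $\Psi$ to first order in $(q_j)$ around $p$:
\[
\Psi=\text{const}+\frac\beta2x^*B(p)x+\mathcal E,\qquad
B(p)=-\delta^{3/2}\,\Re\sum_j\frac{c_jG^\circ(z_j)}{z_j-h-p_j}.
\]
Here $\Re$ of a matrix is its Hermitian part. With $\Delta=\max_j|q_j-p_j|$, the remainder satisfies
\begin{equation}\label{rem}
|\mathcal E|\le C\Omega\min\{\Delta,\Delta^2\}.
\end{equation}
For $\Delta\le1/4$ this is Taylor's formula, and for $\Delta>1/4$ it follows from $|\Psi|\le C\Omega$.

By \eqref{basic} and \eqref{good}, each $B(p)$ obeys the first line of \eqref{Bbounds}. Lemma~\ref{quad}(a) then gives
\begin{equation}\label{meanq}
Q_{B(p)}[q(z)]=m^\circ(z)+O(\delta Y^\circ)=1+O(\delta^{1/10}),\qquad z\in E+\delta\mathcal Z .
\end{equation}
So the continuous map $p\mapsto(Q_{B(p)}[q_j])_j$ sends the polydisc into itself. Let $p$ be a fixed point, which exists by Brouwer's theorem, and put $B=B(p)$. The denominators in $B(p)$ are now $1+O(\delta^{1/10})$, and replacing them by $1$ produces $B_0$. This proves the second line of \eqref{Bbounds}.

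By the choice of $p$, each $q_j-p_j$ is centered under $Q_B$. Hence \eqref{HW} and \eqref{basic} give
\[
Q_B(\Delta>\tau)\le Ce^{-cN\delta\min\{\tau,\tau^2\}},\qquad
\|\Delta\|_{L^8(Q_B)}^2\le\frac{CY^\circ}{N\sqrt\delta}=\frac{C\delta Y^\circ}\Omega .
\]
The first bound and \eqref{rem} show that $|\mathcal E|/\sqrt\delta$ has exponential tails, so $Q_B[e^{4|\mathcal E|}]\le C$. The second gives $\|\mathcal E\|_{L^4(Q_B)}\le C\delta Y^\circ\le C\delta^{3/5}$. Thus $\|e^{-\mathcal E}-1\|_{L^2(Q_B)}\le C\delta^{3/5}$, which implies \eqref{density}.

Finally, $|S(z)|\ge\Im z\ge c\delta$ always. By \eqref{meanq}, \eqref{HW}, and \eqref{density}, we have $|S(z)|\ge1/2$ except with conditional probability $Ce^{-cN\delta}$. This proves the last assertion.
\end{proof}

Let $\EE_1$ denote conditional expectation given $H^\circ$ alone.

\begin{lemma}\label{rowmoments}
Let $H^\circ$ be good, $\zeta\in\mathcal Z$, and $z=E+\delta\zeta$. Put $\eta=h+q(z)-\EE_1[h+q(z)]$. Then
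\begin{gather}
\EE_1[h+q(z)]=m^\circ(z)-\delta T^\circ(\zeta)+O(\delta^{11/10}Y^\circ),\label{mean}\\
\big(\EE_1|\eta|^4\big)^{1/4}\le C\Big(\frac{\delta Y^\circ}\Omega\Big)^{1/2},\qquad
\big(\EE_1|m(z)-m^\circ(z)|^4\big)^{1/4}\le\frac{C\delta Y^\circ}\Omega .\label{fluct}
\end{gather}
\end{lemma}

\begin{proof}
First condition on $h$ as well. By \eqref{density}, conditional $L^p$ norms are at most a constant times $L^{2p}(Q_B)$ norms. Under $Q_B$, the fluctuations of $q(z)$ are of order $\|G^\circ\|_2/N\le C(\delta Y^\circ/\Omega)^{1/2}$. Using \eqref{density} again, we see that the conditional mean of $q(z)$ differs from $Q_B[q(z)]$ by at most $C\delta^{3/5}(\delta Y^\circ/\Omega)^{1/2}$. By Lemma~\ref{quad}(b),
\[
Q_B[q(z)]=m^\circ-\frac1N\tr B_0G^\circ+\frac1N\tr(B_0-B+R)G^\circ .
\]
The second term is $-\delta T^\circ(\zeta)$. By \eqref{Rbound}, \eqref{basic}, and \eqref{Bbounds}, the last term is $O(\delta^{11/10}Y^\circ+\delta^{5/4}Y^\circ)$.

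Next we vary $h$. We have $|\partial_h\Psi|\le C\Omega\sum_j|S(z_j)|^{-1}$, whose conditional moments are $O(\Omega)$. So given $H^\circ$, the logarithm of the density of $X_{11}=\sqrt Nh$ with respect to its original law has Lipschitz constant $C\Omega/\sqrt N$. The original law is bounded and centered, and hence $|\EE_1h|\le C\Omega/N=C\delta^{3/2}$. This proves \eqref{mean}.

The derivative in $h$ of the conditional mean of $q(z)$ is minus the conditional covariance of $q(z)$ and $\partial_h\Psi$. Each $1/S(z_j)$ fluctuates by at most a constant times the fluctuation of $q_j$, in the sense of $L^p$ norms. The covariance is therefore $O(\Omega\cdot\delta Y^\circ/\Omega)=O(1)$. Thus the variation of $h$ contributes $O(N^{-1/2})$ to $\eta$, and $N^{-1/2}\le(\delta/\Omega)^{1/2}$. This proves the first bound in \eqref{fluct}.

For the second, note that $|S'(z)|\le1+N^{-1}|G^\circ x|^2$. By Lemma~\ref{quad}, all its conditional $L^p$ norms are $O(1+\|G^\circ\|_2^2/N)=O(Y^\circ/\sqrt\delta)$. Now use \eqref{Schur} and the moment bound for $1/S$.
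\end{proof}

\subsection{The loop equation}

\begin{lemma}\label{loop}
We have $\EE Y^4\le C$. For every $\zeta\in\mathbb C_+$ other than the $\zeta_j$, the quantity
\[
D=g(\zeta)^2-(\zeta-t)-T(\zeta)
\]
satisfies $\EE|D|^2\to0$.
\end{lemma}

\begin{proof}
We may assume that $\zeta\in\mathcal Z$. Put $z=E+\delta\zeta$, define $\xi_k$ by the identity in \eqref{xi}, and let $\eta_k$ be the analogue of $\eta$ for row $k$. Brackets $\langle\cdot\rangle$ denote averages over $k$. When $H$ is good, $z-m$ is close to $1$ and the $\xi_k$ are small. Expanding $m=\langle(z-m-\xi_k)^{-1}\rangle$ gives
\[
(z-m)\big(1-m(z-m)\big)=-\langle\xi_k\rangle+O(\langle|\xi_k|^2\rangle).
\]
Since $1-m(z-m)=\delta g(\zeta)^2-\delta(\zeta-t)m$, it follows that
\begin{equation}\label{Dexp}
\delta D=-\langle\xi_k+\delta T(\zeta)\rangle+O\big(\langle|\xi_k|^2\rangle+\delta^{11/10}Y^2\big).
\end{equation}

By partial fractions, $T(\zeta)$ is a fixed linear combination of $g(\zeta)$, the $g(\zeta_j)$, and the $\overline{g(\zeta_j)}$. The constants $\delta^{-1/2}$ in \eqref{gdef} cancel because $r(v)/(\zeta-v)=O(v^{-2})$. So for good $H^\circ$, \eqref{fluct} implies
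\begin{equation}\label{Dminor}
\big(\EE_1|T-T^\circ|^4\big)^{1/4}\le\frac{C\sqrt\delta\,Y^\circ}\Omega,\qquad
\big(\EE_1|D-D^\circ|^4\big)^{1/4}\le\frac{C\sqrt\delta\,(Y^\circ)^2}\Omega .
\end{equation}
Now $\xi_1=h+q-m$. By Lemma~\ref{rowmoments} and \eqref{Dminor},
\[
\|\xi_1+\delta T-\eta_1\|_{L^4(\mu)}=o(\delta)\|Y\|_{L^4(\mu)},\qquad
\|\xi_1\|_{L^4(\mu)}^2=o(\delta)\|Y\|_{L^4(\mu)}^2 ,
\]
and the same holds for every row. Hence \eqref{Dexp} becomes
\[
\|D+\delta^{-1}\langle\eta_k\rangle\|_{L^2(\mu)}=o(1)\|Y\|_{L^4(\mu)}^2 .
\]

Take the inner product with $D$, and use $|D|\le CY^2$. By exchangeability and $\EE_1\eta_1=0$,
\[
\EE\big[\langle\eta_k\rangle\overline D\,\big]=\EE\big[\eta_1\overline{(D-D^\circ)}\,\big].
\]
By \eqref{fluct} and \eqref{Dminor}, this is $O(\delta\,\Omega^{-3/2}\EE Y^{5/2})$. We conclude that $\EE|D|^2=o(1)\EE Y^4$. On the other hand, \eqref{basic} and the definition of $D$ give $Y^2\le C(1+|D|)$. Both assertions follow.
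\end{proof}

\section{The pressure}\label{secpressure}

Let $\mathcal H$ be the space of analytic functions $g$ on $\mathbb C_+$ with $\Im g\le0$, with the topology of locally uniform convergence. Each such function has a Nevanlinna representation
\[
g(\zeta)=a-a'\zeta+\int\Big(\frac1{\zeta-v}+\frac v{1+v^2}\Big)\rho(dv),\qquad\int\frac{\rho(dv)}{1+v^2}\le|g(i)|,
\]
with $a$ real, $a'\ge0$, and $\rho$ a positive measure. This agrees with the notation in \eqref{gdef}. The sets $\{|g(i)|\le C\}$ are compact, and convergence of $g$ implies vague convergence of $\rho$. It follows that $T(\zeta)$ and the \emph{pressure}
\[
P=\int r\,d\rho
\]
are jointly continuous in $g\in\mathcal H$ and in $r$, the latter measured by $|\cdot|_*$.

For any continuous $r$ with $|r|_*<\infty$ and $t\in[0,1]$, let $\mathcal S(r,t)$ be the set of $g\in\mathcal H$ that solve
\begin{equation}\label{limit}
g(\zeta)^2=\zeta-t+\int\frac{r(v)\rho(dv)}{\zeta-v},\qquad\zeta\in\mathbb C_+ .
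\end{equation}
Setting $\zeta=i$ shows that every solution satisfies
\begin{equation}\label{apriori}
|g(i)|<2+2|r|_* .
\end{equation}
Lemma~\ref{loop} has the following immediate consequence.

\begin{cor}\label{limits}
For admissible $r$, the laws of $g$ under $\mu$ are tight in $\mathcal H$, and every limit point as $N\to\infty$ is concentrated on $\mathcal S(r,t)$. The variables $g(i)$ and $P$ are bounded in $L^4(\mu)$.
\end{cor}

We shall not need uniqueness for \eqref{limit}. It is enough that all solutions for a steep wall have nearly the same pressure.

\begin{lemma}\label{pressure}
Let $r\ge0$ be continuous with compact support in $[0,\infty)$, let $t\in[0,1]$, and let $g\in\mathcal S(r,t)$.

{\rm(a)} We have $P\le t^2/4$, and the measure $\kappa=r\rho$ is supported in $[0,1]$.

{\rm(b)} For every $\gamma>0$ there is $J_0$, depending only on $\gamma$, such that $P\ge t^2/4-\gamma$ whenever $r\ge J_0$ on $[1/J_0,2]$.

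{\rm(c)} We have $|g(i)|<2$, and $\Re g(\Lambda+i)<-\frac12\sqrt\Lambda$ for $\Lambda\ge2$.
\end{lemma}

\begin{proof}
(a) We may assume $P>0$. Then $\Im g<0$, so $g^2$ takes no value in $[0,\infty)$. Put $U(\zeta)=\int|\zeta-v|^{-2}\kappa(dv)$. By \eqref{limit}, $\Im(g(\zeta)^2)=(1-U(\zeta))\Im\zeta$. Hence $g(\zeta)^2<0$ at every $\zeta\in\mathbb C_+$ with $U(\zeta)=1$.

The set $\mathcal U=\{x\in\mathbb R:U(x)>1\}$ is bounded, and it is open by Fatou's lemma. It has full $\kappa$-measure, because $U=\infty$ holds $\kappa$-almost everywhere. So $x_*=\sup\mathcal U$ satisfies $U(x_*)\le1$, and $\kappa$ is carried by $[0,x_*)$.

Choose $x_n\in\mathcal U$ tending to $x_*$, and $y_n>0$ with $U(x_n+iy_n)=1$. Then $y_n\to0$, since $U(x_*+iy)<1$ for $y>0$. The functions $(x_n+iy_n-v)^{-1}$ have norm one in $L^2(\kappa)$, so we may pass to the limit in \eqref{limit}:
\[
0\ge x_*-t+\int\frac{\kappa(dv)}{x_*-v}\ge x_*-t+\frac P{x_*}.
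\]
Thus $x_*\le t$ and $P\le x_*(t-x_*)\le t^2/4$.

(b) Otherwise there are $r_n$, $t_n$, and $g_n\in\mathcal S(r_n,t_n)$ with $r_n\ge n$ on $[1/n,2]$ and $P_n<t_n^2/4-\gamma$. By (a) and \eqref{limit}, the numbers $g_n(i)$ are bounded. Along a subsequence $t_n\to t$, $g_n\to g$, and $\kappa_n\to\kappa$ weakly on $[0,1]$. The limits satisfy
\[
g(\zeta)^2=\zeta-t+\int\frac{\kappa(dv)}{\zeta-v},
\]
and $\kappa$ has mass $P\le t^2/4-\gamma$. In particular $t>0$.

Since $\rho_n([1/n,2])\le P_n/n$, the Nevanlinna measure of $g$ vanishes on $(0,2)$. So $g$ continues analytically across this interval, with real values on it. Hence $\kappa$ has no mass there, and is concentrated at $0$. But then $0\le g(t/2)^2=-t/2+2P/t$, a contradiction.

(c) By (a), the integral in \eqref{limit} has modulus at most $1/4$ when $\Im\zeta=1$. This gives the bound on $g(i)$. At $\zeta=\Lambda+i$ it gives $\Im g^2>0$ and $\Re g^2\ge\Lambda-5/4$. As $\Im g\le0$, we obtain $\Re g\le-\sqrt{\Lambda-5/4}$.
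\end{proof}

\section{Proof of the upper bound in Theorem~\ref{main}: computation of $Z_r$}\label{secupper}

We first choose the wall. Fix $\gamma\in(0,1/10)$, and take
\begin{equation}\label{params}
0<\e\le\min\{\gamma,1/J_0\},\qquad J=C_1/\e,\qquad\Lambda=J^2 .
\end{equation}
Here $J_0$ comes from Lemma~\ref{pressure}(b), and $C_1\ge1$ is an absolute constant to be chosen in Section~\ref{seclower}. Let $r_0\ge0$ be continuous, supported in $[0,\Lambda+1]$, and equal to $J$ on $[\e,\Lambda]$.

For $\e'>0$ there is a real rational function $\tilde r$ with simple poles, none at a root of $1+v^4$, such that $|\tilde r(v)-(1+v^4)r_0(v)|\le\e'$ on $\mathbb R$. One can take a Riemann sum for the Poisson integral of $(1+v^4)r_0(v)$ at a small height. The functions
\[
r_\pm(v)=\frac{\tilde r(v)\pm\e'}{1+v^4}
\]
are admissible, and satisfy $r_-\le r_0\le r_+$ and $|r_\pm-r_0|_*\le2\e'$. For small $\e'$ their primitives have the following properties, with $C$ absolute:
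\begin{align}
&\Phi_-\le0\ \text{ on }(-\infty,0],\qquad\Phi_-(v)\ge-\frac{C\e'}{1+v^2}\ \text{ on }\mathbb R,\label{Phiminus}\\
&\Phi_+\ge0\ \text{ on }\mathbb R,\qquad\Phi_+\ge1\ \text{ on }[1,\infty),\qquad\Phi_+(v)\le\frac{C\e'}{1+v^2}\ \text{ on }(-\infty,0].\label{Phiplus}
\end{align}

By \eqref{apriori} and continuity, any sequence of solutions for $r_\pm$ with $\e'\to0$ has a subsequence converging to a solution for $r_0$. Hence Lemma~\ref{pressure} shows that, if $\e'$ is small enough, then for all $t\in[0,1]$ and all $g\in\mathcal S(r_\pm,t)$,
\begin{equation}\label{solutions}
\Big|P-\frac{t^2}4\Big|\le2\gamma,\qquad|g(i)|<2,\qquad\Re g(\Lambda+i)<-\frac J2 .
\end{equation}

\begin{lemma}\label{partition}
If $\e'$ is small enough, then
\[
\limsup_{N\to\infty}\frac{\log Z_{r_-}(1)}{\Omega^2}\le-\frac\beta{24}+3\gamma,\qquad
\liminf_{N\to\infty}\frac{\log Z_{r_+}(1)}{\Omega^2}\ge-\frac\beta{24}-3\gamma .
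\]
\end{lemma}

\begin{proof}
Since $\partial_tv_a=1$, we have $\partial_t\log Z_r=-\frac\beta2\Omega^2\,\EE P$. The expectation is bounded uniformly in $t$ and $N$. By Corollary~\ref{limits} and \eqref{solutions}, its limit points lie within $2\gamma$ of $t^2/4$. Fatou's lemma gives
\[
\limsup_{N\to\infty}\Big|\frac1{\Omega^2}\log\frac{Z_{r_\pm}(1)}{Z_{r_\pm}(0)}+\frac\beta{24}\Big|\le2\gamma .
\]
It remains to estimate the partition functions at $t=0$.

For $r_-$ we interpolate from $Z_0(0)=1$. By \eqref{Phiminus},
\[
\partial_\theta\log Z_{\theta r_-}(0)=-\frac\beta2\Omega^2\,\EE\int\Phi_-\,d\rho\le C\e'\Omega^2\,\EE|g(i)|,\qquad0\le\theta\le1,
\]
where the expectations refer to $\theta r_-$. Corollary~\ref{limits}, \eqref{apriori}, and Fatou's lemma show that $\limsup\Omega^{-2}\log Z_{r_-}(0)\le C\e'(1+|r_0|_*)$. This is less than $\gamma$ for small $\e'$.

For $r_+$ we use \eqref{Sosh} at $s=0$, together with Corollary~\ref{limits} and \eqref{apriori} for $r=0$. They show that the event $\{\lambda_1\le2,\ |g(i)|\le2\}$ has $\PP$-probability tending to $F_\beta(0)>0$. On this event $\int\Phi_+d\rho\le2C\e'$ by \eqref{Phiplus}. Hence $\liminf\Omega^{-2}\log Z_{r_+}(0)\ge-\gamma$ for small $\e'$.
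\end{proof}

Now take $t=1$. If $\lambda_k\le2-\delta$, then fewer than $k$ of the $v_a$ are positive. By \eqref{Phiminus}, this implies $\sum_a\Phi_-(v_a)\le k\sup|\Phi_-|$. Therefore
\[
\PP(\lambda_k\le2-\delta)\le e^{k\Omega\sup|\Phi_-|}\,Z_{r_-}(1).
\]
Since $k=o(\Omega)$, $\Omega^2=s^3$, and $\gamma$ is arbitrary, Lemma~\ref{partition} gives the upper bound in Theorem~\ref{main}.

\section{Proof of the lower bound in Theorem~\ref{main}: removal of the outliers}\label{seclower}

In this section $r=r_+$ and $t=1$, so that $E=2-\delta$. Recall that $r\ge0$, and that $r\ge J$ on $[\e,\Lambda]$.

\begin{lemma}\label{outliers}
If the absolute constant $C_1$ in \eqref{params} is large enough, then for all large $N$,
\[
\mu\big(\lambda_1(H^\circ)<E+2\e\delta\big)\ge\tfrac12 .
\]
\end{lemma}

The lower bound follows at once from this lemma. Since $\Phi_+\ge0$,
\[
\PP\big(\lambda_1(H^\circ)<2-(1-2\e)\delta\big)\ge\tfrac12Z_{r_+}(1).
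\]
The matrix $\sqrt{N/(N-1)}\,H^\circ$ is a Wigner matrix of size $N-1$, and $1/N=o(\delta)$. We apply this inequality with $N+1$ in place of $N$ and $\delta/(1-3\e)$ in place of $\delta$. Lemma~\ref{partition} then gives
\[
\liminf_{N\to\infty}\frac1{s^3}\log\PP(\lambda_1\le2-\delta)\ge-\frac{\beta/24+3\gamma}{(1-3\e)^3}.
\]
Letting $\gamma\to0$, and noting that $\e\le\gamma$ and $\lambda_k\le\lambda_1$, we obtain Theorem~\ref{main}. The rest of the section proves Lemma~\ref{outliers}.

\subsection{The barrier}

Put $L=8/\e^2$. Let $u$ be the smallest real number such that
\[
u\ge E+2\e\delta,\qquad u>\lambda_1(H),\qquad W:=\frac{\sqrt\delta}N\tr G(u)^2\le L .
\]
Define $u^\circ$ and $W^\circ$ in the same way from $H^\circ$. If $u>E+2\e\delta$, then $W=L$, and similarly for $H^\circ$. Together with interlacing, this gives
\begin{equation}\label{monotone}
u^\circ\le u,\qquad W^\circ\le W .
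\end{equation}
Write $u^\circ=E+\delta y$. It suffices to prove that $y=2\e$ with probability at least $1/2$. We shall work with the quantities
\[
W^\circ=\int\frac{\rho^\circ(dv)}{(y-v)^2},\qquad
V=\int\frac{r(v)\rho^\circ(dv)}{(y-v)^2},\qquad
\Theta=\max\Big\{\frac{m^\circ(u^\circ)-1}{\sqrt\delta},\,-J\Big\}.
\]

\subsection{Bound on $\Theta$}

Let $n^\circ=\rho^\circ([1,\infty))$. By interlacing and \eqref{Phiplus}, $n^\circ\le\int\Phi_+d\rho$. Lemma~\ref{partition} gives $Z_{r_+}(1)\ge e^{-\beta\Omega^2/2}$ for large $N$. Hence
\begin{equation}\label{count}
\mu(n^\circ>p)\le e^{-\beta\Omega^2(p-1)/2},\qquad p\ge1 .
\end{equation}
Let $\mathcal G$ be the event that $H^\circ$ is good and $n^\circ\le\delta^{-1/4}$. Its complement is negligible, because $\Omega^2\delta^{-1/4}\ge N^{1/6}$.

We claim that there is an absolute constant $C_2$ such that $\Theta_1=C_2\sqrt L\,(Y^\circ+n^\circ)$ satisfies
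\begin{equation}\label{Theta}
\Theta\le\Theta_1\quad\text{always},\qquad
\Theta\le\max\{\Re g^\circ(\Lambda+i)+\Theta_1,\,-J\}\quad\text{if }y>\Lambda .
\end{equation}
Both bounds come from the identity
\[
\frac{m^\circ(u^\circ)-1}{\sqrt\delta}=\Re g^\circ(a+i)+\int\Big(\frac1{y-v}-\frac{a-v}{(a-v)^2+1}\Big)\rho^\circ(dv).
\]
We use it with $a=0$, and with $a=\Lambda$ when $y>\Lambda$. In both cases $0\le a\le y$, so for $v\le-1$ the integrand is at most $(1+v^2)^{-1}$. For $v>-1$ it is at most $(y-v)^{-1}+\frac12$. The mass $n=\rho^\circ((-1,\infty))$ is at most $2Y^\circ+n^\circ$. By the Cauchy-Schwarz inequality and $W^\circ\le L$, the whole integral is at most $Y^\circ+\sqrt{Ln}+n/2$. This proves \eqref{Theta}.

In particular $\sqrt\delta\,|\Theta|=O(\delta^{1/10})$ on $\mathcal G$. Moreover, Corollary~\ref{limits}, \eqref{solutions}, and \eqref{count} give
\begin{equation}\label{ETheta}
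\limsup_{N\to\infty}\EE\Theta_1\le4C_2\sqrt L .
\end{equation}

\subsection{The exchangeability inequality}

We now prove that
\begin{equation}\label{key}
\limsup_{N\to\infty}\EE\big[(V-2W^\circ\Theta)1_{\mathcal G}\big]\le1 .
\end{equation}
Since $u$ depends only on the spectrum, exchangeability and \eqref{monotone} give
\begin{equation}\label{exch}
\frac{\EE W^\circ}{\sqrt\delta}\le\frac{\EE W}{\sqrt\delta}=\EE\big(G(u)^2\big)_{11}=\EE\frac{S'(u)}{S(u)^2}.
\end{equation}
The last equality is the derivative of $G_{11}=1/S$. The random variable on the right is at most $NL/\sqrt\delta$, so we may discard negligible events. To the right of the spectrum of $H^\circ$, the function $S$ increases and $S'$ decreases. Thus whenever $S(u^\circ)>0$, replacing $u$ by $u^\circ$ only increases the right side of \eqref{exch}.

Condition on $H^\circ$ and $h$, assume $\mathcal G$, and apply Lemma~\ref{row}. The error terms below are uniform on $\mathcal G$. The matrix $A=G^\circ(u^\circ)$ satisfies $\|A\|_2^2\le NL/\sqrt\delta$, and \eqref{Bbounds} gives $\|B\|_2\le C\delta\sqrt N$. Put $S_0=u^\circ-m^\circ(u^\circ)$, so that
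\begin{equation}\label{S0}
S_0\ge1-\delta-\sqrt\delta\,\Theta=1+O(\delta^{1/10}).
\end{equation}
By Lemma~\ref{quad}(a) and \eqref{density}, the conditional $L^2$ norm of $S(u^\circ)-S_0$ is at most
\[
|h|+\frac CN\|A\|_2(1+\|B\|_2)\le C\big(N^{-1/2}+\sqrt{\delta/\Omega}+\delta^{3/4}\big)=o(\sqrt\delta).
\]
Since $\|A\|_2/N\le CN^{-1/3}$, the event $S(u^\circ)<1/2$ is negligible by \eqref{HW} and \eqref{density}.

Next consider $S'(u^\circ)=1+N^{-1}x^*A^2x$. All its $L^p(Q_B)$ norms are $O(\delta^{-1/2})$. By \eqref{density}, its conditional mean differs from its $Q_B$-mean by $O(\delta^{1/10})$. Lemma~\ref{quad}(b) and \eqref{Bbounds} show that $Q_B[xx^*]=I-B_0+O(\delta^{3/5})$ in operator norm, and $N^{-1}\tr B_0A^2=V$. So the conditional mean of $S'(u^\circ)$ is $1+W^\circ/\sqrt\delta-V+o(1)$.

Combining the last two paragraphs, we obtain on $\mathcal G$
\[
\EE_1\frac{S'(u)}{S(u)^2}\le\frac1{S_0^2}\Big(1+\frac{W^\circ}{\sqrt\delta}-V\Big)+o(1).
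\]
Since $0\le V\le W^\circ\sup r$, the variable $V$ is bounded and the bracket is positive for large $N$. By \eqref{S0}, $S_0^{-2}\le1+2\sqrt\delta\,\Theta+o(\sqrt\delta)(1+|\Theta|)$. Therefore
\[
\EE_1\frac{S'(u)}{S(u)^2}\le1+\frac{W^\circ}{\sqrt\delta}-V+2W^\circ\Theta+o(1)(1+|\Theta|).
\]
We insert this into \eqref{exch}. The terms $W^\circ/\sqrt\delta$ cancel, and $\EE|\Theta|\le J+\EE\Theta_1$ is bounded. This proves \eqref{key}.

\subsection{Proof of Lemma~\ref{outliers}}

Consider
\[
\Xi=V-2W^\circ\Theta+2L\Theta_1 .
\]
By \eqref{Theta} we have $\Xi\ge V\ge0$. By \eqref{ETheta} and \eqref{key}, $\limsup\EE[\Xi1_{\mathcal G}]\le C_3L^{3/2}$ with $C_3$ absolute.

By Corollary~\ref{limits} and \eqref{solutions}, with probability tending to one the event $\mathcal G$ occurs, $|g^\circ(i)|\le2$, and $\Re g^\circ(\Lambda+i)\le-J/2$. Suppose that this is so and that $y>2\e$. Then $W^\circ=L$, and there are two cases.

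Suppose first that $y\le\Lambda$. For $v<\e$ we have $(1+v^2)/(y-v)^2\le2/\e^2$. So the eigenvalues with $v<\e$ contribute at most $4/\e^2=L/2$ to $W^\circ$. All the others lie in $[\e,\Lambda]$, where $r\ge J$. Hence $\Xi\ge V\ge JL/2$.

Suppose instead that $y>\Lambda$. Then \eqref{Theta} gives $\Theta\le\Theta_1-J/2$, and hence $\Xi\ge JL$.

By Markov's inequality,
\[
\limsup_{N\to\infty}\mu(y>2\e)\le\frac{2C_3\sqrt L}J=\frac{2\sqrt8\,C_3}{C_1}.
\]
This is less than $1/2$ when $C_1$ is large enough. The proof of Lemma~\ref{outliers}, and with it that of Theorem~\ref{main}, is complete. \qed

\begin{thebibliography}{99}

\bibitem{BBD} J. Baik, R. Buckingham, and J. DiFranco, Asymptotics of Tracy-Widom distributions and the total integral of a Painlev\'e II function, \emph{Comm. Math. Phys.} 280 (2008), 463--497.

\bibitem{BBBK} J. Baslingker, R. Basu, S. Bhattacharjee, and M. Krishnapur, Optimal tail estimates in $\beta$-ensembles and applications to last passage percolation, arXiv:2405.12215.

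\bibitem{BSS} J. Batson, D. Spielman, and N. Srivastava, Twice-Ramanujan sparsifiers, \emph{SIAM J. Comput.} 41 (2012), 1704--1721.

\bibitem{BB} R. Bauerschmidt and T. Bodineau, A very simple proof of the LSI for high temperature spin systems, \emph{J. Funct. Anal.} 276 (2019), 2582--2588.

\bibitem{BEMN} G. Borot, B. Eynard, S. N. Majumdar, and C. Nadal, Large deviations of the maximal eigenvalue of random matrices, \emph{J. Stat. Mech.} (2011), P11024.

\bibitem{BL} H. J. Brascamp and E. H. Lieb, On extensions of the Brunn-Minkowski and Pr\'ekopa-Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation, \emph{J. Funct. Anal.} 22 (1976), 366--389.

\bibitem{DM} D. S. Dean and S. N. Majumdar, Large deviations of extreme eigenvalues of random matrices, \emph{Phys. Rev. Lett.} 97 (2006), 160201.

\bibitem{DIK} P. Deift, A. Its, and I. Krasovsky, Asymptotics of the Airy-kernel determinant, \emph{Comm. Math. Phys.} 278 (2008), 643--678.

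\bibitem{Du} X. Duan, Tail asymptotics of the Tracy-Widom $\beta$ distribution to all orders, arXiv:2612.41254.

\bibitem{EX} L. Erd\H os and Y. Xu, Small deviation estimates for the largest eigenvalue of Wigner matrices, \emph{Bernoulli} 29 (2023), 1063--1079.

\bibitem{EYY} L. Erd\H os, H.-T. Yau, and J. Yin, Rigidity of eigenvalues of generalized Wigner matrices, \emph{Adv. Math.} 229 (2012), 1435--1515.

\bibitem{FS} O. Feldheim and S. Sodin, A universality result for the smallest eigenvalues of certain sample covariance matrices, \emph{Geom. Funct. Anal.} 20 (2010), 88--123.

\bibitem{GH} A. Guionnet and J. Husson, Large deviations for the largest eigenvalue of Rademacher matrices, \emph{Ann. Probab.} 48 (2020), 1436--1465.

\bibitem{GZ} A. Guionnet and O. Zeitouni, Concentration of the spectral measure for large matrices, \emph{Electron. Comm. Probab.} 5 (2000), 119--136.

\bibitem{Jo} K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, \emph{Duke Math. J.} 91 (1998), 151--204.

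\bibitem{Le} M. Ledoux, Deviation inequalities on largest eigenvalues, in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1910, Springer, 2007, 167--219.

\bibitem{LR} M. Ledoux and B. Rider, Small deviations for beta ensembles, \emph{Electron. J. Probab.} 15 (2010), 1319--1343.

\bibitem{RRV} J. Ram\'irez, B. Rider, and B. Vir\'ag, Beta ensembles, stochastic Airy spectrum, and a diffusion, \emph{J. Amer. Math. Soc.} 24 (2011), 919--944.

\bibitem{So} A. Soshnikov, Universality at the edge of the spectrum in Wigner random matrices, \emph{Comm. Math. Phys.} 207 (1999), 697--733.

\bibitem{SV} N. Srivastava and R. Vershynin, Covariance estimation for distributions with $2+\varepsilon$ moments, \emph{Ann. Probab.} 41 (2013), 3081--3111.

\bibitem{TW1} C. A. Tracy and H. Widom, Level-spacing distributions and the Airy kernel, \emph{Comm. Math. Phys.} 159 (1994), 151--174.

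\bibitem{TW2} C. A. Tracy and H. Widom, On orthogonal and symplectic matrix ensembles, \emph{Comm. Math. Phys.} 177 (1996), 727--754.

\end{thebibliography}

\end{document}
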